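\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The optimal Durfee inequality for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Milnor number of an isolated complete intersection singularity of dimension $n\geq 2$ exceeds $2^n$ times its geometric genus, and that no larger constant works in all codimensions. For surfaces, this settles the conjecture with which Kerner and N\'emethi replaced Durfee's inequality. In higher dimensions, we also obtain their codimension-dependent bound up to one error term, the Milnor number of a hyperplane section.
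\end{abstract}

\maketitle

\section{Introduction}

\noindent
Our main result compares two numerical invariants of an isolated complete intersection singularity. Let $(X,0)\subset(\CC^N,0)$ be such a singularity, of dimension $n$, cut out by $r=N-n\geq1$ equations $f_1,\dots,f_r$ that vanish to order at least $2$. Its \emph{Milnor number} $\mu>0$ is the middle Betti number of the Milnor fibre. Its \emph{geometric genus} is $p_g:=\dim(\omega_X/\pi_*\omega_Y)_0$, where $\pi\colon Y\to X$ is a resolution. For $n\geq2$ this equals $\dim(R^{n-1}\pi_*\mathcal O_Y)_0$. We determine how small $\mu/p_g$ can be in each dimension.

The statement needs two more pieces of notation. Let $\mu_i$ be the Milnor number of the section of $X$ by a general linear subspace of codimension $i$ through the origin. Writing $|\beta|$ for the sum of the coordinates of a vector $\beta$, set
\[
\tau_n:=\int_{[0,1]^r}\bigl(2|\beta|\bigr)^n\,d\beta
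\qquad\text{and}\qquad
C_{n,r}:=2^n\,\frac{r(r+1)\cdots(r+n-1)}{\tau_n}\,.
\]
Thus $C_{n,1}=(n+1)!$, and $C_{n,r}$ tends to $2^n$ as $r\to\infty$.

\begin{theorem}\label{thm:main}
Every isolated complete intersection singularity of dimension $n\geq2$ satisfies
\[
\mu>2^n\,p_g\qquad\text{and}\qquad \mu+\mu_1\geq C_{n,r}\,p_g\,.
\]
For each $n$, the constant $2^n$ is the largest one that is valid in all codimensions.
\end{theorem}

Durfee \cite{Dur} conjectured in 1978 that $\mu\geq6p_g$ for all complete intersection surface singularities. Kerner and N\'emethi \cite{KN1} disproved this for $r\geq2$. They conjectured instead that $\mu>4p_g$ when $n=2$, and that $\mu\geq C_{n,r}\,p_g$ when $n\geq3$; they write $C_{n,r}$ in terms of Stirling numbers. They verified these bounds for homogeneous equations \cite{KN2} and for certain non-degenerate equations with large Newton diagrams \cite{KN3}.

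Theorem~\ref{thm:main} proves their conjecture $\mu>4p_g$ in full. The closest earlier result is due to Enokizono \cite{Eno}, following Koll\'ar and N\'emethi \cite{KoN}. He bounds the signature $4p_g-\mu-b_1$ of the Milnor fibre by a negative quantity, where $b_1$ is the first Betti number of the link. This gives $\mu>4p_g$ when $b_1$ is small. For $n\geq3$, Theorem~\ref{thm:main} proves the form of their conjecture that is uniform in $r$. It does not prove the finer bound $\mu\geq C_{n,r}\,p_g$, from which it differs by the term $\mu_1$.

We claim nothing new for hypersurfaces. Sharper bounds in that case are the subject of the recent preprint \cite{Yau}, which also works with colengths of adjoint ideals and relates their first differences to a hyperplane section.

\medskip
\noindent
The method resembles the work of McCabe and Smith on Hilbert series \cite{MS}, and uses their limit over a cube. They sift out the terms of a power series whose exponents are divisible by a large integer. The residues fill a cube, so the limit is governed by the fibres of a linear map on that cube, and convexity then controls the fibres. When the integer is a prime $p$ and the coefficients have characteristic $p$, the sifting operator is essentially the Cartier operator, which detects $p_g$. Two cubes appear in our limit: $[0,1]^N$ from the exponents of the variables, and $[0,1]^r$ from the exponents of the equations. The geometric genus is bounded by the integral of a certain function over the second cube, while $\mu+\mu_1$ is determined by its integral over a simplex. The function is convex by Teissier's local analogue of the Brunn--Minkowski inequality, and this lets us compare the two integrals.

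We borrow two further ideas. Differentiating powers of an equation inside a Frobenius power, in order to produce the Jacobian ideal, appears in \cite{KLZ} and \cite{BS}. Extracting a convex function from leading terms goes back to Okounkov \cite{Oko}.

\medskip
\noindent
The next two examples show that the constant and the hypothesis in Theorem~\ref{thm:main} are sharp.

\begin{example}\label{ex:quadrics}
Let $f_1,\dots,f_r$ be general quadratic forms. Then $p_g$ is the dimension of the part of the coordinate ring of degree at most $r-n$, namely $\sum_k\binom rk\binom{r-k}{n}=2^{r-n}\binom rn$. The L\^e--Greuel formula gives $\mu_i+\mu_{i+1}=2^r\binom{N-1-i}{r-1}$, so $\mu\sim2^rr^n/n!$ as $r\to\infty$. Hence $\mu/p_g\to2^n$, which proves the last assertion of Theorem~\ref{thm:main}. For $n=2$ one finds $\mu=4p_g+2^r-1$. \hfill$\diamond$
\end{example}

\begin{example}
For a curve with $\rho$ branches, $p_g$ is the delta invariant and $\mu=2p_g-\rho+1$; see \cite{BG}. The inequality $\mu>2p_g$ therefore fails for every curve. \hfill$\diamond$
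\end{example}

We prove Theorem~\ref{thm:main} in \S\ref{sec:proof}. Some consequences, and the part of the problem that we leave open, are in \S\ref{sec:other}.

\section{Proof of the Main Theorem}\label{sec:proof}

\noindent
There are four steps. Step~1 encodes the Milnor numbers in a convex function. Step~2 uses sifting to prove the second inequality, and deduces the first one for $n\geq4$. Step~3 treats surfaces and Step~4 treats threefolds. In Steps~1 and~2 we allow $n=1$.

By finite determinacy we may take the $f_h$ to be polynomials. We choose general linear coordinates $x_1,\dots,x_N$, and let $X_i$ be the section of $X$ on which the last $i$ of them vanish. Put $S:=\CC[[x_1,\dots,x_N]]$ and $A:=S/(f_1,\dots,f_r)$, with maximal ideals both denoted $\fm$. We write $\col$ for colength, $e(\cdot)$ for Hilbert--Samuel multiplicity, $\square:=[0,1]^r$, and $\Delta_t:=\{\beta\in\RR_{>0}^r:|\beta|=t\}$.

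Let $m$ be the multiplicity of $X$. Then $\mu_0=\mu$ and $\mu_n=m-1$, and we set $\mu_{n+1}:=1$. Define $a_0,\dots,a_n$ by
\begin{equation}\label{eq:a}
\mu_i+\mu_{i+1}=\binom{N-1-i}{r-1}\,a_i\,.
\end{equation}
We have $a_n=m$, and the corresponding numbers for $X_i$ are $a_i,\dots,a_n$.

For $\beta$ uniform in $\square$, the variable $\xi:=2|\beta|-r$ is symmetric, with $\EE\,\xi^2=r/3$ and $\EE\,\xi^4=r^2/3-2r/15$. Hence
\begin{equation}\label{eq:tau}
\begin{aligned}
\tau_2&=r^2+\tfrac13r, & \tau_4&=r^4+2r^3+\tfrac13r^2-\tfrac2{15}r,\\
\tau_3&=r^3+r^2, & \tau_5&=r^5+\tfrac{10}3r^4+\tfrac53r^3-\tfrac23r^2 .
\end{aligned}
\end{equation}

\subsection*{Step 1}

The \emph{Jacobian module} $M$ is the $A$-submodule of $A[y_1,\dots,y_r]$ generated by the linear forms $\ell_i:=\sum_h(\partial_if_h)\,y_h$ for $1\leq i\leq N$. Its power $M^j$ has finite colength in the module $A[y]_j$ of forms of degree $j$. We use the following known formula. For integers $t\geq1$ and $c\geq0$,
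\begin{equation}\label{eq:BR}
\lim_{k\to\infty}\frac{\col(\fm^{kc}M^{kt})}{k^{N-1}}=\frac{t^{r-1}}{(r-1)!}\,G(t,c),
\quad\text{where}\quad
G(t,c):=\frac1{n!}\sum_{i=0}^n\binom ni a_i\,t^{n-i}c^i .
\end{equation}
Indeed, the limit is $\sum_i e_i\,t^{N-1-i}c^i/\bigl((N-1-i)!\,i!\bigr)$, where the $e_i$ are the associated Buchsbaum--Rim multiplicities of $M$ \cite{KT}, and $e_i=\mu_i+\mu_{i+1}$ by the L\^e--Greuel formula \cite{Gaf}.

For $w=(\beta,c)\in\NN^r\times\NN$, let $\fb_w$ be the ideal of those $g\in A$ for which $\fm^cM^{|\beta|}$ contains an element of the form $g\,y^\beta+(\text{lexicographically smaller terms})$. Then
\begin{equation}\label{eq:lead}
\fb_w\fb_{w'}\subseteq\fb_{w+w'}
\qquad\text{and}\qquad
\col(\fm^cM^j)=\sum_{|\beta|=j}\col\fb_{(\beta,c)} .
\end{equation}
If $L\geq1$ satisfies $\fm^LA[y]_1\subseteq M$, then $\fm^{L|w|}\subseteq\fb_w\subseteq\fm^{|w|}$.

For any ideal $\fb\supseteq\fm^l$, the space $\fb/\fm\fb$ lies in the kernel of $x_N$ on $A/\fm\fb$. Its dimension is therefore at most $\col(\fm^{l+1}+(x_N))\leq m(l+1)^{n-1}$. When $w\leq w'$ coordinatewise, we have $\fb_{w'}\supseteq\fm^{L|w'-w|}\fb_w$. So there is a constant $K$, depending only on $L$, $m$ and $n$, such that
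\begin{equation}\label{eq:lip}
\col\fb_{w'}\leq\col\fb_w+K\,|w'-w|\,|w'|^{n-1}\qquad\text{for }w\leq w' .
\end{equation}

\begin{proposition}\label{p:phi}
There is a continuous function $\varphi$ on $\Omega:=\RR_{>0}^r\times\RR_{\geq0}$, homogeneous of degree $n$ and bounded on bounded sets, such that $\varphi(w)=\lim_k e(\fb_{kw})/(n!\,k^n)$ at lattice points. The functions $\varphi^{1/n}$ and $\varphi$ are convex, and the mean of $\varphi(\cdot,c)$ over $\Delta_t$ is $G(t,c)$.
\end{proposition}

\begin{proof}
The ring $A$ is complete and reduced. For a graded family of $\fm$-primary ideals $I_k$ in such a ring, the limits of $\col(I_k)/k^n$ and $e(I_k)/(n!\,k^n)$ exist and are equal \cite[Theorem~6.5]{Cut}. Taking $I_k=\fb_{kw}$ defines a homogeneous function $\varphi$ on nonnegative rational vectors, with $\varphi(w)=O(|w|^n)$.

The inequality $e(IJ)^{1/n}\leq e(I)^{1/n}+e(J)^{1/n}$ of Teissier and Rees--Sharp \cite{RS}, together with \eqref{eq:lead}, shows that $\varphi^{1/n}$ is subadditive, hence convex. So $\varphi$ extends continuously to each of the parts $c>0$ and $c=0$ of $\Omega$. The extension is continuous on all of $\Omega$, because $0\leq\varphi(\beta,c)-\varphi(\beta,0)\leq Kc(|\beta|+c)^{n-1}$.

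Suppose that $w_k/k\to w\in\Omega$. Placing $w_k$ between multiples of two rational points near $w$ and applying \eqref{eq:lip}, we find $\col(\fb_{w_k})/k^n\to\varphi(w)$. The last assertion now follows from \eqref{eq:BR}, \eqref{eq:lead} and dominated convergence.
\end{proof}

Since $G(t,c)$ is the mean of $\varphi(t\beta,c)$ over $\beta\in\Delta_1$, the triangle inequality in $L^n$ shows that $G^{1/n}$ is convex. For $n\geq2$, its second derivative in $c$ at $(1,0)$ gives $a_1^2\leq a_0a_2$. The same holds for the sections $X_i$, so the sequence $(a_i)$ is log-convex. If all $f_h$ lie in $\fm^\nu$, then $M^k\subseteq\fm^{(\nu-1)k}A[y]_k$. On the curve $X_{n-1}$ this gives $a_{n-1}\geq(\nu-1)a_n$. Since we may take $\nu\geq2$, we obtain
\begin{equation}\label{eq:logconvex}
a_i\geq(\nu-1)\,a_{i+1}\geq a_{i+1}
\qquad\text{and, for }n\geq2,\qquad a_0+a_2\geq2a_1 .
\end{equation}

The remaining ingredient of this step compares the fibres of $\beta\mapsto|\beta|$ on the cube with its fibres on the orthant. It plays the role that the combinatorial inequality of \cite{KN2} plays for homogeneous equations.

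\begin{proposition}\label{p:slice}
Let $0<t<r$, and let $\psi$ be a bounded convex function on $\Delta_t$. The mean of $\psi$ over $\Delta_t\cap\square$ is at most its mean over $\Delta_t$.
\end{proposition}

\begin{proof}
We may assume $r\geq2$. For $h<h'$, let $\Pi_{hh'}$ be the operator that averages over the segments of $\Delta_t$ on which only $\beta_h$ and $\beta_{h'}$ vary. It replaces $(\beta_h,\beta_{h'})$ by $(\beta_h+\beta_{h'})(u,1-u)$ and integrates over $0<u<1$, so it preserves convexity.

The cube meets each such segment in a subsegment with the same midpoint, or not at all. The mean of a convex function over an interval does not decrease when the interval is enlarged about its midpoint. Hence applying $\Pi_{hh'}$ to a convex function does not decrease its mean over $\Delta_t\cap\square$. The same then holds for the average $\Pi$ of all the $\Pi_{hh'}$, and for its powers.

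Each $\Pi_{hh'}$ is an orthogonal projection in $L^2(\Delta_t)$, and only the constants are fixed by all of them. By the spectral theorem, $\Pi^k\psi$ converges in $L^2(\Delta_t)$ to the mean of $\psi$ over $\Delta_t$. Letting $k\to\infty$ proves the claim.
\end{proof}

\subsection*{Step 2}

Take a log resolution $\pi\colon Y\to X$ of the maximal ideal; for a curve, take the normalization. Let $E_1,\dots,E_\rho$ be the prime divisors over the origin, and let $v_1,\dots,v_\rho$ be their valuations. Since the coordinates are general, they all have the same order $m_\iota$ along $E_\iota$. Let $\omega$ be the generator of $\omega_X$ given by the residue of $dx_1\cdots dx_N/(f_1\cdots f_r)$. For $c\in\RR$, set
\[
\fa_c:=\{g\in S: v_\iota(g)+\ord_{E_\iota}(\omega)+1>c\,m_\iota\ \text{ for all }\iota\},
\qquad q(c):=\col\fa_c .
\]
These ideals contain the $f_h$ and satisfy $(\fa_{c+1}:x_i)=\fa_c$. The function $q$ is a nondecreasing step function with $q(0)=p_g$. Fix $c_0\in\NN$ with $\fa_{-c_0}=S$, and define
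\[
Q(c):=\int_{[0,1]^N}q(|u|+c)\,du .
\]

We now reduce modulo primes. Choose a finitely generated ring $R\subset\CC$ over which these data are defined, for $X$ and for its sections. Since $R$ is countable, it has a sequence of maximal ideals such that each nonzero element lies in only finitely many of them. Let $\Bbbk$ be the algebraic closure of the residue field and $p$ its characteristic. The phrases ``$p\gg0$'' and ``$p\to\infty$'' refer to this sequence. By generic flatness and base change, each of the following is preserved for $p\gg0$:
\begin{itemize}
\item the resolution, with the orders of $\omega$ and of the coordinates along each $E_\iota$;
\item the function $q$ on any given bounded interval;
\item the entire Hilbert--Samuel function of any given $\fm$-primary ideal defined over the fraction field of $R$.
\end{itemize}
The constants $L$, $m$ and $K$ also remain valid. We keep the same letters for the objects over $\Bbbk$, except that $\varphi$, $G$ and $Q$ always come from characteristic zero.

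Put $B:=A[y]/(y_1^p,\dots,y_r^p)$, and let $\theta(j,c)$ be the colength of the image of $\fm^cM^j$ in $B_j$.

\begin{lemma}\label{l:upper}
For $\epsilon\in\{0,1\}$, $c\in\NN$ and $t\geq0$, we have
\[
\limsup_{p\to\infty}\ \frac1{p^N}\sum_{j\leq tp}\theta(j,\epsilon j+c)\ \leq\ G(1,\epsilon)\int_{\square\cap\{|\beta|\leq t\}}|\beta|^n\,d\beta .
\]
\end{lemma}

\begin{proof}
A leading term whose exponents are all less than $p$ is still a leading term in $B$. So $\theta(j,c')$ is at most the sum of $\col\fb_{(\beta,c')}$, computed over $\Bbbk$, over those $\beta\in\{0,\dots,p-1\}^r$ with $|\beta|=j$.

Suppose that $w_p/p\to w\in\Omega$. Choose a rational $u\in\Omega$ with $u\leq w$, strictly so in every positive coordinate of $w$, and choose $k$ with $ku$ integral. For $p\gg0$ we have $\lfloor p/k\rfloor ku\leq w_p$. Moreover, $\fb_{\lfloor p/k\rfloor ku}$ contains the $\lfloor p/k\rfloor$-th power of the reduction of the characteristic zero ideal $\fb_{ku}$. By \eqref{eq:lip},
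\[
\limsup_{p\to\infty}\frac{\col\fb_{w_p}}{p^n}\leq\frac{e(\fb_{ku})}{n!\,k^n}+K\,|w-u|\,|w|^{n-1}.
\]
Letting $k\to\infty$ and then $u\to w$ bounds the left side by $\varphi(w)$.

The normalized colengths are uniformly bounded. Hence Fatou's lemma bounds the limit superior in the statement by the integral of $\varphi(\beta,\epsilon|\beta|)$ over $\square\cap\{|\beta|\leq t\}$. Now apply Propositions~\ref{p:slice} and~\ref{p:phi} on each fibre of $\beta\mapsto|\beta|$.
\end{proof}

The ring $B$ is an associated graded module of $P:=S/(f_1^p,\dots,f_r^p)$. For $\beta\in\{0,\dots,p-1\}^r$, put
\[
\langle\beta\rangle:=\prod_h(-1)^{\beta_h}\beta_h!\,f_h^{\,p-1-\beta_h},
\]
and let $P_j$ be the ideal of $P$ generated by the $\langle\beta\rangle$ with $|\beta|\leq j$. Since the $f_h$ form a regular sequence, $\langle\beta\rangle\mapsto y^\beta$ identifies $P_j/P_{j-1}$ with $B_j$. The derivation $\partial_i$ maps $P_j$ into $P_{j+1}$ and induces multiplication by $\ell_i$. Multiplication by $f_h$ maps $P_j$ into $P_{j-1}$ and induces $-\partial/\partial y_h$. For an ideal $T\subseteq P$, write $\gr_jT$ for the image of $T\cap P_j$ in $B_j$, so that $\col T=\sum_j\col\gr_jT$.

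Define the \emph{sifting operator} on $S=\Bbbk[[x]]$ by
\[
\Psi\Bigl(\sum_w c_w\,x^w\Bigr):=\sum_w\bigl(c_{pw+(p-1,\dots,p-1)}\bigr)^{1/p}\,x^w .
\]
Up to a shift of exponents and the roots of the coefficients, this is the operator $\Psi_p$ of \cite{MS}. It satisfies $\Psi(g^pH)=g\Psi(H)$ and $\Psi\circ\partial_i=0$. Moreover, $H\mapsto(\Psi(x^bH))_b$, with $b\in\{0,\dots,p-1\}^N$, is a semilinear bijection from $S$ to a direct sum of $p^N$ copies of $S$.

On any smooth variety, the same formula in any local coordinates gives the Cartier operator $\mathcal C$ on top-degree forms \cite[\S1.3]{BK}. Coordinates adapted to $E_\iota$ show that $\ord_{E_\iota}(\mathcal C\eta)+1\geq(\ord_{E_\iota}(\eta)+1)/p$. Ambient coordinates that include $f_1,\dots,f_r$, at a smooth point of $X$, show that $\mathcal C(g\omega)=\Psi(g\langle0\rangle)\,\omega$; compare \cite{Fed}. Since $x^b\in\fa_{|b|-c_0}$, it follows that
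\begin{equation}\label{eq:cartier}
\Psi\bigl(x^b\langle0\rangle\bigr)\in\fa_{(|b|-c_0)/p}\qquad\text{for all }b\in\NN^N .
\end{equation}
For $l\in\ZZ$, set
\[
T_l:=\bigl\{H\in S:\Psi(x^bH)\in\fa_{(l+|b|-c_0)/p}\ \text{ for all }b\in\NN^N\bigr\}.
\]

\begin{lemma}\label{l:T}
The $T_l$ form a decreasing chain of ideals containing $f_1^p,\dots,f_r^p$. Regarded as ideals of $P$, they have the following properties.
\begin{enumerate}
\item[(a)] $(T_{l+1}:x_i)=T_l$ and $\partial_iT_l\subseteq T_{l-1}$.
\item[(b)] $\col T_l=\sum_b q\bigl((l+|b|-c_0)/p\bigr)$, summed over $b\in\{0,\dots,p-1\}^N$. In particular, $\col T_l/p^N\to Q(c)$ when $l/p\to c$.
\item[(c)] $\col\gr_jT_l\leq\theta(j,j+l)$ whenever $j+l\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $(\fa_{c+1}:x_i)=\fa_c$, the condition indexed by $b$ is unchanged when $p$ is added to a coordinate of $b$. This proves (b) and the first half of (a). Thus $T_l$ is a closed subspace stable under each $x_i$, hence an ideal. It contains $f_h^p$ because $\Psi(x^bf_h^p)=f_h\Psi(x^b)$. The second half of (a) follows from $\Psi(x^b\partial_iH)=-\Psi\bigl((\partial_ix^b)H\bigr)$.

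By \eqref{eq:cartier} we have $\langle0\rangle\in T_0$, so $x^\gamma\partial^\alpha\langle0\rangle\in T_{|\gamma|-|\alpha|}$. The image of this element in $B_{|\alpha|}$ is $x^\gamma\ell^\alpha$, which proves (c).
\end{proof}

Taking $l=0$ in Lemma~\ref{l:T} and $\epsilon=1$ in Lemma~\ref{l:upper} gives
\begin{equation}\label{eq:twisted}
Q(0)\leq2^{-n}\tau_n\,G(1,1).
\end{equation}
Next consider the Frobenius power $T:=\fa_0^{[p]}$, which consists of the $H$ with $\Psi(x^bH)\in\fa_0$ for all $b$. It has colength $p^Np_g$, is stable under every $\partial_i$, and contains $\fm^{c_0}\langle0\rangle$ by \eqref{eq:cartier}. Hence $\col\gr_jT\leq\theta(j,c_0)$, and Lemma~\ref{l:upper} with $\epsilon=0$ gives
\begin{equation}\label{eq:weak}
2^np_g\leq\tau_n\,a_0/n!\,.
\end{equation}
By \eqref{eq:a}, this is the inequality $C_{n,r}\,p_g\leq\mu+\mu_1$.

We close this step by deducing $\mu>2^np_g$ in most cases. If $r=1$, then $\mu_1\leq\mu$ by \cite{Tei}, so $(n+1)!\,p_g\leq2\mu$. This suffices for $n\geq3$. Assume now that $r\geq2$.

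For $n=4$, equations \eqref{eq:a} and \eqref{eq:logconvex} give
\[
\mu\geq\tbinom{r+3}4a_0-\tbinom{r+2}3a_1+\tbinom{r+1}2a_2-ra_3
\geq\tbinom{r+3}4a_0-\tbinom{r+2}3a_1+\tbinom r2(2a_1-a_0).
\]
The total coefficient of $a_1$ on the right is negative, so we may replace $a_1$ by $a_0$. We obtain $24\mu\geq(r^4+2r^3+11r^2-14r)\,a_0>\tau_4a_0$, and \eqref{eq:weak} gives $\mu>16p_g$.

For $n\geq5$, we use $\mu\geq\binom{N-1}{r-1}a_0-\binom{N-2}{r-1}a_1\geq\binom{N-2}{n}a_0$. By \eqref{eq:weak}, it is enough to show that
\[
\tau_n<(r-1)\,r\cdots(r+n-2).
\]
For $n=5$, the right side exceeds the left by $\frac r3(5r^3+10r^2-13r-18)>0$. Integration by parts gives
\[
\int_\square\bigl(2|\beta|-r\bigr)|\beta|^n\,d\beta=n\int_\square|\beta|^{n-1}\sum_h\beta_h(1-\beta_h)\,d\beta ,
\]
and the inner sum lies between $0$ and $|\beta|-|\beta|^2/r$. Hence $0\leq\tau_{n+1}-r\tau_n\leq n\bigl(\tau_n-\tau_{n+1}/(2r)\bigr)\leq n\tau_n/2$. So $\tau_{n+1}\leq(r+n-1)\tau_n$, and the claim follows by induction.

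\subsection*{Step 3}

In low dimensions we need lower bounds on $q$, and these come from hyperplane sections. Let $n\geq2$. The divisor of $x_N$ on $Y$ is $Y_1+\sum m_\iota E_\iota$, where $Y_1$ is smooth and transversal to the exceptional divisor. We use $Y_1$ as the resolution of $X_1$, and so on, and write $q_i$ and $Q_i$ for the functions attached to $X_i$. Taking the residue of $g\omega/x_N$ along $Y_1$ shows that $\fa_{c+1}$ restricts into the ideal $\fa_c$ of $X_1$. Therefore
\begin{equation}\label{eq:restrict}
q(c+1)-q(c)=\col\bigl(\fa_{c+1}+(x_N)\bigr)\geq q_1(c).
\end{equation}
For curves the function $q$ is explicit. We write $x_+:=\max(x,0)$.

\begin{lemma}\label{l:curve}
Let $n=1$, and let $\delta$ be the delta invariant. Then $q(c)=\delta+\sum_\iota\lfloor cm_\iota\rfloor$ for $c\geq0$, and $2\delta+m-\rho=ra_0$. For $c\leq0$, we have
\[
Q(c)\geq\int_\square\bigl((a_0+a_1)|\beta|+a_1c\bigr)_+\,d\beta .
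\]
\end{lemma}

\begin{proof}
The first formula is immediate from the definition. The second follows from \eqref{eq:a} and $\mu=2\delta-\rho+1$ \cite{BG}. The fractional part of $m_\iota|u|$ is uniformly distributed, and $\sum m_\iota=m=a_1$. So
\[
Q(0)=\delta+\tfrac12\bigl(m(r+1)-\rho\bigr)=\int_\square(a_0+a_1)|\beta|\,d\beta .
\]
Subtracting the bound that Lemmas~\ref{l:T} and~\ref{l:upper} give for the degrees $j\leq tp$, we find
\[
\liminf_{p\to\infty}\frac1{p^N}\sum_{j>tp}\col\gr_jT_0\geq\int_{\square\cap\{|\beta|>t\}}(a_0+a_1)|\beta|\,d\beta .
\]
For $k\geq0$ we have $x_N^k\gr_jT_{-k}\subseteq\gr_jT_0$, and so $\col\gr_jT_{-k}\geq\col\gr_jT_0-km\operatorname{rank}B_j$. Let $k/p\to-c$, sum over $j>tp$, and take $t=-a_1c/(a_0+a_1)$.
\end{proof}

Now let $n=2$, and let $\delta$, $\rho$ and $m_\iota$ refer to the curve $X_1$. For $u$ uniform in $[0,1]^N$, write $|u|=j+\vartheta$ with $j\in\NN$ and $0\leq\vartheta<1$. Iterating \eqref{eq:restrict} gives
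\[
q(j+\vartheta)\geq p_g+j\Bigl(\delta+\sum_\iota\lfloor\vartheta m_\iota\rfloor\Bigr)+\binom j2m .
\]
The variable $\vartheta$ is uniform, and it is independent of each single coordinate of $u$. Hence $j$ has conditional mean $N/2-\vartheta$, mean $(r+1)/2$ and variance $(r+3)/12$. It follows that $\EE\binom j2=\tau_2/8$, and that
\[
\EE\bigl(j\lfloor\vartheta m_\iota\rfloor\bigr)=\sum_{k=0}^{m_\iota-1}\frac k{m_\iota}\Bigl(\frac N2-\frac{2k+1}{2m_\iota}\Bigr)=\frac{(r+1)(m_\iota-1)}4-\frac{m_\iota^2-1}{12m_\iota}\,.
\]
By Lemma~\ref{l:curve} we have $2\delta+m-\rho=ra_1$. Taking expectations and using \eqref{eq:twisted}, we get
\[
p_g+\frac{r(r+1)}4a_1-\frac m{12}+\frac{\tau_2}8m\ \leq\ Q(0)\ \leq\ \frac{\tau_2}8(a_0+2a_1+m).
\]
This simplifies to $4p_g\leq\frac16r(3r+1)a_0-\frac23ra_1+\frac13m$. On the other hand, \eqref{eq:a} gives $\mu=\binom{r+1}2a_0-ra_1+m-1$. Hence
\begin{equation}\label{eq:surface}
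\mu-4p_g\geq\tfrac13r(a_0-a_1)+\tfrac23m-1 .
\end{equation}
The right side is positive, because $a_0\geq a_1$ and $m\geq2$. This proves the theorem for surfaces.

\subsection*{Step 4}

It remains to treat $n=3$ with $r\geq2$. Let $\Gamma:=\tau_3a_0/6-8p_g$, which is nonnegative by \eqref{eq:weak}. We have $\mu=\binom{r+2}3a_0-\binom{r+1}2a_1+ra_2-a_3+1$. Using $a_0\geq2a_1-a_2$ and $a_3\leq a_2$, we obtain
\begin{equation}\label{eq:three}
\mu-8p_g>\tfrac16r(r+1)(a_1-a_2)-\tfrac16(r-2)(r-3)\,a_2+\Gamma .
\end{equation}
This settles $r=2$ and $r=3$. For $r\geq4$ we need a lower bound on $\Gamma$. It rests on the following growth estimate, whose proof is a two-variable instance of Green's hyperplane restriction argument \cite{Gre}.

\begin{lemma}\label{l:growth}
Let $A'$ be a complete two-dimensional Cohen--Macaulay local $\Bbbk$-algebra with residue field $\Bbbk$. If $\fq$ is primary to the maximal ideal and $\fc$ is an ideal of finite colength, then
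\[
\col(\fq\fc)\leq\col\fc+\sqrt{2e(\fq)\col\fc}+e(\fq).
\]
\end{lemma}

\begin{proof}
Let $(u,v)$ be a minimal reduction of $\fq$. Then $A'$ is free of rank $e:=e(\fq)$ over $\Bbbk[[u,v]]$. Write the $(u,v)$-adic associated graded module of $A'/\fc$ as $\Bbbk[u,v]^e/W$. Let $e-h_d$ be the dimension of the span of $W_d$ over $\Bbbk(u,v)$, and put $h:=\sum_dh_d$. The space $W_d$ projects injectively to some $e-h_d$ of the coordinates, so $\dim W_d\leq(e-h_d)(d+1)$. Since $0\leq h_d\leq e$, we get
\[
h^2\leq2e\sum_d(d+1)h_d\leq2e\col\fc .
\]
For a general linear form $g$ in $u$ and $v$, the cokernel of $g$ on the graded module has dimension $h$. So the cokernel of $g$ on $A'/\fc$, and hence also its kernel, has dimension at most $h$. That kernel is isomorphic to the kernel of $\fc/g\fc\to A'/gA'$. The image of this map needs at most $e$ generators over the discrete valuation ring $\Bbbk[[u,v]]/(g)$. Thus $\dim\fc/\fq\fc\leq\dim\fc/(u,v)\fc\leq h+e$.
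\end{proof}

Assume $r\geq4$. Put $s:=(N-1)/2=r/2+1$ and $k:=\lfloor sp\rfloor$. A prime will denote the image in $P':=P/x_NP$, which is the ring $P$ attached to the surface $X_1$. We first claim that
\begin{equation}\label{eq:tangent}
\sum_j\col\gr_jT_{-j}\ \geq\ \col T_{-k}+\sum_j(k-j)\col\gr_jT'_{-k}\,.
\end{equation}
Set $U(j,l):=\dim P_j/(T_l\cap P_j)$ and $V(j,l):=\dim P/(T_l+P_j)$, so that $U+V=\col T_l$. Define $U'$ and $V'$ in the same way in $P'$. The colength of $\gr_jT_l$ equals both $U(j,l)-U(j-1,l)$ and $V(j-1,l)-V(j,l)$. Using the first expression for $j\leq k$ and the second for $j>k$, we rewrite the left side of \eqref{eq:tangent} as
\[
\col T_{-k}+\sum_{0\leq j<k}\bigl(U(j,-j)-U(j,-j-1)\bigr)-\sum_{j\geq k}\bigl(V(j,-j)-V(j,-j-1)\bigr).
\]
By Lemma~\ref{l:T}(a), the difference $U(j,l)-U(j,l-1)$ is the dimension of the kernel of $x_N$ on $P_j/(T_l\cap P_j)$. It equals the dimension of the cokernel, so it is at least $U'(j,l)$. In the same way $\col T_l-\col T_{l-1}=\col T'_l$. Subtracting gives $V(j,l)-V(j,l-1)\leq V'(j,l)$. Both $U'$ and $V'$ are nondecreasing in $l$. So the last display is at least
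\[
\col T_{-k}+\sum_{0\leq j<k}U'(j,-k)-\sum_{j\geq k}V'(j,-k),
\]
which is the right side of \eqref{eq:tangent}.

Next we pass to the limit in \eqref{eq:tangent}. For $\beta\in\{0,\dots,p-1\}^r$, let $\fc_\beta$ be the ideal of lexicographic leading coefficients at $y^\beta$ of $\gr_{|\beta|}T'_{-k}$. For $\gamma\in\NN^r$, let $\fq_\gamma$ be the reduction of the characteristic zero ideal $\fb_{(\gamma,|\gamma|)}$ of $X_1$. Let $\psi(\gamma):=\varphi_1(\gamma,|\gamma|)$, where $\varphi_1$ is the function of Proposition~\ref{p:phi} for $X_1$.

The ideal $T'_{-k}$ contains $\langle0\rangle$, and it is stable under the $f_h$ and under $x_i\partial_{i'}$ for $i,i'<N$. Hence $\fc_0$ is the unit ideal and, for fixed $\gamma$ and $p\gg0$,
\[
\fq_\gamma\fc_\beta\subseteq\fc_{\beta+\gamma}\subseteq\fc_\beta
\qquad\text{whenever }\beta+\gamma\in\{0,\dots,p-1\}^r .
\]
Taking $\gamma$ to be a unit vector shows that the functions $\beta/p\mapsto p^{-2}\col\fc_\beta$ are uniformly bounded. By Lemma~\ref{l:growth} they are then uniformly Lipschitz. Along a subsequence, they converge uniformly to a Lipschitz function $F\geq0$ on $\square$.

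At an interior point where $F$ is differentiable, Lemma~\ref{l:growth} gives $\gamma\cdot\nabla F\leq\sqrt{2e(\fq_\gamma)F}$ for every nonzero $\gamma\in\NN^r$. Replacing $\gamma$ by its large multiples, and then using continuity, we get
\begin{equation}\label{eq:grad}
\gamma\cdot\nabla F\leq2\sqrt{\psi(\gamma)F}\leq\tfrac12F+2\psi(\gamma)\qquad\text{for all }\gamma\in\RR_{>0}^r .
\end{equation}
Since $\col T'_{-k}=\col T_{-k}-\col T_{-k-1}$, Lemma~\ref{l:T}(b) shows that $\int_\square F=\dot Q(-s)$, where
\[
\dot Q(c)=\int_{[0,1]^{N-1}}\bigl(q(|u|+c+1)-q(|u|+c)\bigr)\,du
\]
is the derivative of $Q$. Divide \eqref{eq:tangent} by $p^N$, and bound its left side by Lemmas~\ref{l:T}(c) and~\ref{l:upper}. The result is
\begin{equation}\label{eq:limit}
\frac{\tau_3a_0}{48}\ \geq\ Q(-s)+\dot Q(-s)-\int_\square\Bigl(|\beta|-\frac r2\Bigr)F(\beta)\,d\beta .
\end{equation}
We estimate the three terms on the right in turn.

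\emph{The first term.} The middle expression in \eqref{eq:restrict} is nondecreasing in $c$, so $q$ is convex on $\ZZ$. Also $q(c)\geq q(\lfloor c\rfloor)$, and $\lfloor|u|-s\rfloor$ has mean $N/2-s-1/2=0$ on $[0,1]^N$. Jensen's inequality gives $Q(-s)\geq p_g$.

\emph{The second term.} By \eqref{eq:restrict}, we have $\dot Q\geq Q_1\geq0$ and $\dot Q_1\geq Q_2$. Apply Lemma~\ref{l:curve} to $X_2$, and use $a_2\geq a_3$ and $(a_2+a_3)^2\geq4a_2a_3$. This gives
\[
\dot Q(-s)\geq\int_{-\infty}^{-s}Q_2\geq\frac1{2a_3}\int_\square\bigl((a_2+a_3)|\beta|-a_3s\bigr)_+^2\,d\beta\geq\frac{a_2}2D,
\]
where $D:=\int_\square(2|\beta|-s)_+^2\,d\beta$. Put $d:=r/2-1$. Since $\xi$ is symmetric, $D=d^2+r/3-\EE(\xi-d)_+^2$. From $(\xi-d)_+\leq\xi_+^2/(4d)$ we get $\EE(\xi-d)_+^2\leq r^2/(96d^2)\leq1/6$. Thus
\[
D\geq(r/2-1)^2+r/3-1/6 .
\]

\emph{The third term.} Put $\gamma(\beta):=\bigl(\beta_h(1-\beta_h)/2\bigr)_h$. Integration by parts and \eqref{eq:grad} give
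\[
\int_\square\Bigl(|\beta|-\frac r2\Bigr)F=\int_\square\gamma(\beta)\cdot\nabla F\leq\tfrac12\dot Q(-s)+2\int_\square\psi(\gamma(\beta))\,d\beta .
\]
The variables $\beta_h(1-\beta_h)/2$ and $\beta_h/6$ have the same mean. The distribution function of the first is $1-\sqrt{1-8x}$ on $[0,1/8]$, and that of the second is $6x$ on $[0,1/6]$. The first is the smaller for $x<1/9$ and the larger for $x>1/9$. Hence every convex function has at least as large a mean under the second variable. Applying this to one coordinate at a time, and then using Propositions~\ref{p:slice} and~\ref{p:phi}, we get
\[
\int_\square\psi(\gamma(\beta))\,d\beta\leq\frac1{36}\int_\square\psi(\beta)\,d\beta\leq\frac{\tau_2}{288}(a_1+2a_2+a_3).
\]

Inserting these estimates into \eqref{eq:limit}, and using $a_3\leq a_2$ once more, yields
\[
\Gamma\geq2Da_2-\tfrac1{18}\tau_2\,(a_1+3a_2).
\]
Together with \eqref{eq:three} and \eqref{eq:tau}, this gives
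\[
\mu-8p_g>\frac{r(3r+4)}{27}\,(a_1-a_2)+\frac{6r^2-31r+36}{54}\,a_2 .
\]
Both terms are nonnegative for $r\geq4$. The proof of Theorem~\ref{thm:main} is complete. \qed

\section{Further Connections}\label{sec:other}

\noindent
We record some by-products of the proof and indicate where it stops.

\subsection*{Equations of Large Order}

Suppose that every $f_h$ vanishes to order at least $\nu$. By \eqref{eq:a} and \eqref{eq:logconvex}, we have $\mu_1\leq\frac n{(N-1)(\nu-1)}(\mu+\mu_1)$. So Theorem~\ref{thm:main} gives
\[
\mu\geq\Bigl(1-\frac n{(N-1)(\nu-1)}\Bigr)\,C_{n,r}\,p_g .
\]
For general forms of degree $\nu$, the ratio $\mu/p_g$ tends to $C_{n,r}$ as $\nu\to\infty$; see \cite{KN2}. Hence, for fixed $n$ and $r$, the infimum of $\mu/p_g$ over all singularities with equations of order at least $\nu$ converges to $C_{n,r}$. No homogeneity or non-degeneracy hypothesis is needed.

For surfaces, the term $\mu_1$ cannot be deleted from Theorem~\ref{thm:main}. Indeed, $C_{2,r}=4+8/(3r+1)$, whereas $\mu/p_g=4+O(r^{-2})$ in Example~\ref{ex:quadrics}. Deleting it for $n\geq3$ is the part of the Kerner--N\'emethi conjecture that we have not proved.

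\subsection*{The Signature}

For a surface, Durfee's formula \cite{Dur} expresses the signature of the Milnor fibre as $\sigma=4p_g-\mu-b_1$. Inequality \eqref{eq:surface} therefore gives $\sigma\leq1-\frac23m-b_1$. This recovers the negativity proved in \cite{Eno}, with a bound that improves as the multiplicity and the first Betti number of the link grow.

\subsection*{Eulerian Averages}

The volume of the slab $j\leq|u|<j+1$ in $[0,1]^N$ is $E(N,j)/N!$, where $E(N,j)$ is an Eulerian number. These numbers are the coefficients of the asymptotic polynomial of \cite{MS} in the standard grading. Thus \eqref{eq:twisted} bounds an Eulerian average of the colengths $q(0),\dots,q(N-1)$, and this bound can be attained.

\begin{example}
Let $X$ be the cone over a smooth hypersurface of degree $\nu$. Then $q(c)=\binom{\nu+\lfloor c\rfloor}N$ for $0\leq c<N$, and $a_i=\nu(\nu-1)^{n-i}$. After multiplication by $N!$, inequality \eqref{eq:twisted} reads $\sum_jE(N,j)\binom{\nu+j}N\leq\nu^N$. By Worpitzky's identity, equality holds. \hfill$\diamond$
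\end{example}

It would be interesting to know exactly which complete intersections of dimension at least two give equality in \eqref{eq:twisted}.

\end{document}
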